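# One Force, One Solution, or a Strange Attractor: A Dichotomy for the 2D Stochastic Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the global random attractor of the two-dimensional Navier–Stokes equations driven by a smooth steady force and a nondegenerate white-in-time noise with power-law spectrum. For every viscosity and every force, the attractor is either a single point, or it carries an SRB measure of positive entropy and contains a weak horseshoe. The first case occurs exactly when the top Lyapunov exponent is nonpositive, the critical value zero included. In particular, positive topological entropy forces chaos of typical solutions. The proof rests on a new estimate: the norm of the linearized flow is multiplicative up to a factor whose logarithm has bounded moments, uniformly in time.

## 1. Introduction

A dissipative system can be complicated in three increasingly strong senses. Its attractor may have more than one point. It may have positive topological entropy. Finally, typical orbits may be unstable, with statistics given by a Sinai–Ruelle–Bowen (SRB) measure. For deterministic systems these properties are far apart. A limit cycle has zero entropy, and a horseshoe can coexist with a sink that attracts almost every orbit.

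The passage from entropy to horseshoes begins with Katok [K], whose theorem on hyperbolic measures was carried to Hilbert spaces by Lian and Young [LY]. Huang and Lu [HL] dispensed with hyperbolicity. They showed that a compact invariant set of an injective continuous random dynamical system has a weak horseshoe and is Li–Yorke chaotic as soon as its topological entropy is positive. Their intended examples are random attractors of stochastic PDEs. Their theorem leaves open when such an attractor has positive entropy, and whether typical solutions see the resulting chaos.

We show that for the Navier–Stokes equations with nondegenerate white noise, the three properties coincide. Consider the vorticity equation on a flat two-dimensional torus,

$$dw=\big(\nu\Delta w-B(w,w)+f\big)\,dt+Q\,dW. \tag{1.1}$$

Here $\nu>0$, the force $f$ is smooth with zero mean, and $Q$ multiplies the Fourier mode $k$ by $q_k$. Our hypothesis (Q), stated in Section 2, holds whenever $q_k\asymp|k|^{-\alpha}$ with $\alpha>7$. Let $\mathcal A(\omega)$ be the global random attractor, and let $\lambda$ be the top Lyapunov exponent of the unique stationary measure.

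**Main Theorem.** *Assume (Q). For every $\nu$ and $f$, exactly one of the following holds.*

1. *$\lambda\le0$, and $\mathcal A(\omega)$ is almost surely a single point.*
2. *$\lambda>0$, the sample measures of the stationary measure are SRB measures of positive entropy, and $\mathcal A$ has positive topological entropy, contains a weak horseshoe and is Li–Yorke chaotic.*

There is thus no intermediate regime, such as a random periodic or quasi-periodic attractor, and no horseshoe without a positive exponent. The expected positivity of $\lambda$ at small viscosity is equivalent to the existence of a second solution on the attractor.

The first alternative is the "one force, one solution" principle. It is known for the Burgers equation [EKMS] and for the Navier–Stokes equations at large viscosity [M]. Crauel and Flandoli [CF2] found that additive noise can collapse a nontrivial attractor. Flandoli, Gess and Scheutzow [FGS] derived collapse from local stability and rare contracting events, and our treatment of $\lambda<0$ follows their idea. For general random systems the sign of the exponent does not decide the question [SV].

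When $\lambda=0$ there is no local stability. The results we know in this case concern weak synchronization, that is, of pairs of orbits, for finite-dimensional stochastic flows [Ba, CGS]. Here we must control the whole attractor of a PDE, whose linearization has no bounded inverse.

On the chaotic side, $\lambda>0$ is known for Galerkin truncations at small viscosity [BP], which then have horseshoes [HZ]. Lian, Liu, Lu and Zhang proved a general criterion by which $\lambda>0$ gives the SRB property [LLLZ1]. They also constructed forces with $\lambda>0$ for a finite-rank noise [LLLZ2]. We obtain the consequences of $\lambda>0$ from their criterion and from [HL]. Our contribution is the converse: any nontrivial attractor forces $\lambda$ to be strictly positive. We do not treat finite-rank noise, and we do not prove that $\lambda>0$ for any particular parameters satisfying (Q).

The main estimate, Theorem 2.1, bounds the loss of norm when two stretches of the linearized flow are composed. For power-law noise, finiteness of $\lambda$ was proved in [HPRY], and unique ergodicity of the projective process in [LLL, PR]. We need control of fluctuations and argue differently. We vary the solution on a very short time interval while leaving its past and future unchanged. This gives a small-ball estimate in the spirit of Norris's lemma [N], which we combine with an explicit computation using the Green function of the torus. When $\lambda=0$, it follows that the logarithm of the size of a small attractor behaves like a critical random walk. An argument of Lamperti type [La] shows that it cannot return to order one in finite mean time, whereas Kac's lemma says that it must, unless the attractor is a point.

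Section 2 states the results, and Section 3 collects basic lemmas. Sections 4, 5 and 6 prove the three theorems of Section 2.

## 2. Statement of Results

### 2.1. The random dynamical system

Let $\mathbb T^2$ be the quotient of $\mathbb C$ by a lattice. Let $H$ be the space of real $L^2$ functions of zero mean, with norm $\|\cdot\|$. Put $\|u\|_s=\|(1-\Delta)^{s/2}u\|$, and write $\|\cdot\|_{i\to j}$ for the operator norm from $H^i$ to $H^j$. The nonlinearity is

$$B(u,v)=\{\Delta^{-1}u,v\},\qquad \{a,b\}=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b .$$

Let $(e_k)$ be the real Fourier basis of $H$, with $-\Delta e_k=|k|^2e_k$. Let $W$ be a cylindrical Wiener process on $H$, and let $Qe_k=q_ke_k$. We assume throughout:

**(Q)** For some integer $m\ge6$ and some $c>0$, we have $\sum_k|k|^{2m}q_k^2<\infty$ and $q_k\ge c|k|^{-m-2}$ for all $k$.

Let $(\Omega,\mathbb P,\theta)$ be the two-sided path space of $QW$ with its time-one shift, which is an ergodic Polish system. Equation (1.1) generates a smooth random dynamical system $\phi(n,\omega)$ on $H$. Its derivatives are compact, and the maps and their derivatives are injective by backward uniqueness [KS, T].

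### 2.2. The attractor and the stationary measure

There is a global random attractor [CF1, KS]. It is a random compact set $\mathcal A(\omega)\subset H$, measurable with respect to the past noise, which attracts bounded sets in the pullback sense and satisfies $\phi(n,\omega)\mathcal A(\omega)=\mathcal A(\theta^n\omega)$.

There is a stationary measure $\mu$, which is unique by Lemma 3.3. Its sample measures are $\mu_\omega=\lim_n\phi(n,\theta^{-n}\omega)_*\mu$. We write $h_\mu$ for their entropy relative to the noise. The topological entropy $h_{\rm top}(\phi,\mathcal A)$ and Li–Yorke chaos are understood as in [HL].

A *weak horseshoe* is a pair of closed bounded sets $U_1,U_2$ at positive distance with the following property. For some $b>0$, almost every $\omega$ and all large $n$, there is a set of at least $bn$ times in $[0,n)$ along which every itinerary through $U_1,U_2$ is followed by a point of $\mathcal A(\omega)$.

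Unless an initial condition is specified, $(w_t)_{t\in\mathbb R}$ is the stationary solution. We let $\mathcal F_t$ be generated by this solution and the noise increments up to time $t$. Since the variables $w_{-n}$ are tight and $\mathcal A$ attracts bounded sets, $w_0\in\mathcal A(\omega)$ almost surely.

Let $J_{r,t}$ be the solution operator, from time $r$ to time $t$, of the linearized equation

$$\partial_t\eta=\nu\Delta\eta+M_{w_t}\eta,\qquad M_v\eta=-B(v,\eta)-B(\eta,v).$$

Set

$$a(r,t)=\log\|J_{r,t}\|,\qquad \lambda=\lim_{n\to\infty}\frac{a(0,n)}n,\qquad D(r,k,n)=a(r,k)+a(k,n)-a(r,n)\ge0 .$$

### 2.3. Main results

**Theorem 2.1.** *For every $p<\infty$, each $a(r,n)$ belongs to $L^p$, and*

$$\sup_{r\le k\le n}\mathbb E\,D(r,k,n)^p<\infty,$$

*where $r,k,n$ are integers. Consequently $\lambda$ is finite, and $\lambda n\le\mathbb E\,a(0,n)\le\lambda n+C$ for all $n\ge 1$.*

**Theorem 2.2.** *If $\lambda\le0$, then $\mathcal A(\omega)$ is almost surely a single point.*

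**Theorem 2.3.** *The following are equivalent.*

- (a) *With positive probability, $\mathcal A(\omega)$ has more than one point.*
- (b) *For some $u,u'\in H$, the distance $\|\phi(n,\omega)u-\phi(n,\omega)u'\|$ does not tend to zero in probability.*
- (c) *$\mathcal A$ is Li–Yorke chaotic.*
- (d) *$\mathcal A$ has a weak horseshoe.*
- (e) *$h_{\rm top}(\phi,\mathcal A)>0$.*
- (f) *$\lambda>0$.*
- (g) *The $\mu_\omega$ are SRB measures, and $h_\mu$ is positive and equals the sum of the positive Lyapunov exponents.*

The Main Theorem follows from Theorem 2.3.

## 3. Basic Lemmas

The letters $c,C,K$ denote positive constants that depend only on the equation and may change from line to line. Further dependence is shown by subscripts.

### 3.1. Energy estimates

We use two standard moment bounds [KS, Section 2.4] for the solution starting at $u\in H$. First,

$$\mathbb E_u\|w_t\|^{2p}\le e^{-ct}\|u\|^{2p}+C_p\qquad(p\ge 1). \tag{3.1}$$

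Second, every moment of $\sup_{[1/4,1]}\|w\|_m^2+\int_{1/4}^1\|w\|_{m+1}^2$ is bounded by a polynomial in $\|u\|$.

For an interval $I$ of length at most one, put

$$\Lambda(I)=\exp\Big(C_0\Big(1+\sup_I\|w\|_m^4+\int_I\|w\|_{m+1}^2\,dt\Big)\Big),\qquad \Lambda_n=\Lambda([n,n+1]),$$

with $C_0$ large. For the stationary solution, $\log\Lambda_n$ has all moments.

Sobolev multiplication gives, for integers $0\le j\le m+1$,

$$\|M_v\eta\|_{j-1}+\|M_v^*\eta\|_{j-1}\le C\|v\|_{\max(j,3)}\|\eta\|_j. \tag{3.2}$$

Thus a solution of the linearized equation satisfies $\frac d{dt}\|\eta\|_j^2+c\|\eta\|_{j+1}^2\le C\|w\|_{m+1}^2\|\eta\|_j^2$. The same holds for the adjoint equation in reversed time. Hence, for $r<t$ in $I$ and $0\le i\le j\le m+1$,

$$\|J_{r,t}\|_{i\to j}+\|J_{r,t}^*\|_{i\to j}\le\Lambda(I)\,(t-r)^{-(j-i)/2}. \tag{3.3}$$

Let $\rho$ be a solution of the linearized equation, or the difference between $w$ and another solution with the same noise. Since $|\langle B(\rho,w),\rho\rangle|\le C\|w\|\,\|\rho\|^{1/2}\|\rho\|_1^{3/2}$, we have

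$$\tfrac d{dt}\|\rho\|^2+c\|\rho\|_1^2\le C_1\|w\|^4\|\rho\|^2. \tag{3.4}$$

A difference of solutions satisfies the linearized equation with source $-B(\rho,\rho)$, and $\|B(\rho,\rho)\|_{-1}\le C\|\rho\|\,\|\rho\|_1$. Therefore

$$\|\rho_{n+1}-J_{n,n+1}\rho_n\|\le\Lambda_n\|\rho_n\|^2. \tag{3.5}$$

### 3.2. Local modification of a solution

The next lemma is a finite-difference form of the cutoff construction used in proofs of the strong Feller property (compare [FM]).

**Lemma 3.1.** *There is $K$ with the following property. Let $I=[r,r+\delta]$ with $\delta\le1$, let $R\ge2$, and let $w$ be a solution started before time $r$. Let $y_r$ be $\mathcal F_r$-measurable. Let $G$ be a smooth deterministic path in $H^{m+2}$ that vanishes outside the first half of $I$. Suppose that*

$$\|y_r\|_{m+1}+\delta\sup\|G'\|_{m+2}\le\varepsilon\le R^{-K}.$$

*Then there is a process $(\tilde w_t)_{t\ge r}$ such that:*

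1. *Given $\mathcal F_r$, its law is within $R^K\varepsilon/\delta$ in total variation of the law of the solution started at $w_r+y_r$.*
2. *On $\{\Lambda(I)\le R\}$, we have $\tilde w_t=w_t$ for $t\ge r+\delta$, and $\sup_I\|\tilde w-w\|_{m+1}\le R^K\varepsilon$. If $y_r=0$, then also $\sup_I\|\tilde w-w-G\|_3\le R^K\varepsilon\delta$ on this event.*

*Proof.* Let $\zeta$ be a smooth cutoff equal to $1$ on the first half of $I$ and to $0$ at $r+\delta$, with $|\zeta'|\le C/\delta$. Starting from $y_r$, solve

$$\partial_ty=\nu\Delta y+M_wy-\zeta B(y,y)+G'$$

until the stopping time $\tau=\inf\{t:\Lambda([r,t])>R\}\wedge(r+\delta)$. By (3.2),

$$\tfrac d{dt}\|y\|_{m+1}^2+c\|y\|_{m+2}^2\le C\big(\|w\|_{m+1}^2+\|y\|_{m+1}^2\big)\|y\|_{m+1}^2+2\|G'\|_{m+1}\|y\|_{m+1}.$$

Gronwall's inequality and the smallness of $\varepsilon$ show that $y$ exists up to $\tau$, with norm at most $R^C\varepsilon$ in $L^\infty H^{m+1}\cap L^2H^{m+2}$.

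The process $\tilde w=w+\zeta y$ solves (1.1) with the extra adapted force $F=\zeta'y+G'$. After $\tau$, continue it with no extra force. By (Q), $\|Q^{-1}F\|_{L^2H}\le R^C\varepsilon/\delta$. Girsanov's theorem and Pinsker's inequality give the first assertion.

On $\{\Lambda(I)\le R\}$ we have $\tau=r+\delta$, so $\tilde w=w$ from then on. Finally, $\tilde w-w-G=\zeta(y-G)$, and $\|\partial_t(y-G)\|_3\le R^C\varepsilon$ by the equation for $y$. This gives the last bound. ∎

### 3.3. Contraction and mixing

**Lemma 3.2.** *Given $R$ and $\ell$, there are an integer $T$ and an event of positive probability, determined by the noise on $[0,T]$, on which $\phi(T,\omega)$ maps the ball of radius $R$ into the unit ball with Lipschitz constant at most $e^{-\ell}$.*

*Proof.* Let $dz=(\nu\Delta z+f)\,dt+Q\,dW$ with $z_0=0$. Every mode is forced, so the event $\sup_{[0,T]}\|z\|_3\le\eta$ has positive probability for all $T$ and $\eta>0$. Fix a small $\eta$. On this event, $v=w-z$ satisfies $\frac d{dt}\|v\|^2\le-c\|v\|^2+C\eta^4$. Thus $\|w_t\|\le R+1$ on $[0,T]$, and $\|w_t\|\le2\eta$ after a time depending only on $R$. Apply (3.4) and take $T$ large. ∎

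**Lemma 3.3.** *The transition probabilities satisfy $\|P_n(u,\cdot)-\mu\|_{TV}\le Ce^{-cn}(1+\|u\|^2)$.*

*Proof.* Take two initial conditions in the unit ball at distance $\varepsilon$. The difference of their solutions solves the equation linearized about their midpoint. By (3.3) and (3.4), with probability at least $3/4$ its $H^{m+1}$ norm at time $1/2$ is at most $C\varepsilon$, and $\Lambda([1/2,1])\le C$. If $\varepsilon$ is small, Lemma 3.1 with $G=0$ shows that the two laws at time one are within $1/2$ in total variation.

Together with Lemma 3.2, this gives for every $R$ a time $T$ such that $\|P_T(u,\cdot)-P_T(u',\cdot)\|_{TV}\le1-c_R$ whenever $\|u\|,\|u'\|\le R$. Harris's theorem [HMS, Theorem 1.5] now applies, with the Lyapunov function given by (3.1). ∎

## 4. Proof of Theorem 2.1

In this section, $X$ denotes a nonnegative random variable that may change from line to line and satisfies $\mathbb EX^p\le C_p$ for all $p$. We write $\log^-s=\max(0,-\log s)$.

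### 4.1. An irreducibility lemma

Three interactions suffice to connect any two directions, at polynomial cost.

**Lemma 4.1.** *Let $0<\varepsilon\le1/2$. If $\|\xi\|_6,\|\chi\|_6\le1$ and $\|\xi\|,\|\chi\|\ge\varepsilon$, then there are $k_1,k_2,k_3$ with*

$$|\langle\chi,M_{e_{k_3}}M_{e_{k_2}}M_{e_{k_1}}\xi\rangle|\ge\varepsilon^K\big(|k_1||k_2||k_3|\big)^{m+4}.$$

*Proof. Step 1: a kernel formula.* Put $S=(\partial_1-i\partial_2)^2=4\partial_z^2$. Integration by parts gives

$$\langle\chi,M_{\Delta\psi}\Delta\varphi\rangle=-\int\psi\,\mathcal B(\chi,\varphi), \tag{4.1}$$

where

$$\mathcal B(\chi,\varphi)=\Delta\{\chi,\varphi\}-\{\chi,\Delta\varphi\}=\{\Delta\chi,\varphi\}+\operatorname{Im}\big(S\chi\,\overline{S\varphi}\big).$$

Note that $M_{\Delta\psi}\Delta\varphi$ is supported in $\operatorname{supp}\psi$.

Let $\mathcal G$ be the Green function of $\Delta$, and put $g=S\mathcal G$. Away from the origin, $\Delta\mathcal G$ is constant. Hence $g$ is an elliptic function, and $g(z)+1/(\pi z^2)$ is holomorphic near its only pole $z=0$. Use $\mathcal G(z-\cdot)$ in place of $\chi$ in (4.1). For $z\notin\operatorname{supp}\psi$, the function $\tilde\varphi=\Delta^{-1}M_{\Delta\psi}\Delta\varphi$ then satisfies

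$$\tilde\varphi(z)=-\int\psi(y)\operatorname{Im}\big(g(z-y)\overline{S\varphi(y)}\big)\,dy,\qquad S\tilde\varphi(z)=2i\int\psi(y)\,g''(z-y)\overline{S\varphi(y)}\,dy .$$

Now let $\varphi=\Delta^{-1}\xi$ and $h_i=\Delta\psi_i$. Assume that the support of $\psi_2$ is disjoint from those of $\psi_1$ and $\psi_3$. The formulas above give

$$\langle\chi,M_{h_3}M_{h_2}M_{h_1}\xi\rangle=\iiint\psi_1(z_1)\psi_2(z_2)\psi_3(z_3)\,\mathcal K(z_1,z_2,z_3), \tag{4.2}$$

where

$$\mathcal K=\mathcal B\big(\chi,\operatorname{Im}(\bar\sigma\,g(\cdot-z_2))\big)(z_3),\qquad \sigma=2i\,g''(z_2-z_1)\overline{S\varphi(z_1)} .$$

*Step 2: a point where the kernel is not small.* The functions $\varphi$ and $\chi$ are bounded in $C^4$, and $\|S\varphi\|,\|S\chi\|\ge c\varepsilon$. Choose $z_1$ with $|S\varphi(z_1)|\ge c\varepsilon$. There is a disc of radius $c\varepsilon$ on which $|S\chi|\ge c\varepsilon$. In this disc choose $z_2$ at distance at least $c'\varepsilon$ from the pole and the four zeros of $g''(\cdot-z_1)$. Then $|\sigma|\ge c\varepsilon^5$.

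For $z_3=z_2+re^{i\vartheta}$ with $r$ small,

$$\begin{aligned}\mathcal K&=2\operatorname{Re}\big(\sigma\,S\chi(z_3)\,\overline{g''(z_3-z_2)}\big)+O(|\sigma|r^{-3})\\&=-\frac{12}{\pi r^4}\operatorname{Re}\big(\sigma\,S\chi(z_2)e^{4i\vartheta}\big)+O(|\sigma|r^{-3}).\end{aligned}$$

Choose $\vartheta$ to maximize the first term, and let $r$ be a small multiple of $\varepsilon$. Then $|\mathcal K|\ge|\sigma|\ge c\varepsilon^5$.

*Step 3: passage to Fourier modes.* On a $c\varepsilon$-neighborhood of $(z_1,z_2,z_3)$, the kernel has Lipschitz constant at most $\varepsilon^{-C}$. Let $\psi_i$ be nonnegative bumps of mass one about $z_i$, with radius a large fixed power of $\varepsilon$. Then (4.2) has modulus at least $c\varepsilon^5$. On the other hand,

$$\sum_k|k|^{m+4}|\langle h_i,e_k\rangle|\le C\|h_i\|_{m+6}\le\varepsilon^{-C}.$$

Expanding the $h_i$ in the basis $(e_k)$ proves the lemma. ∎

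### 4.2. Joining the past to the future

Fix $0<t\le1$ and write $J=J_{-t,0}$. Let $U$ and $V$ be random operators on $H$ of norm at most one. We assume that $U$ is a measurable function of $(w_s)_{s\le-t}$, and that $V$ is a measurable function of $(w_s)_{s\ge0}$. The constants below do not depend on $t$, $U$ or $V$.

**Lemma 4.2.** *Let $h$ be deterministic, with $\|h\|_{m+2}\le1$. For $x\ge1+\log(1/t)$ and every $p$,*

$$\mathbb P\big(\|VM_hJU\|\ge e^{-x},\ \|VJU\|\le e^{-Kx}\big)\le C_px^{-p}.$$

*Proof.* We may assume that $x$ is large. Put $R=e^x$, $n=\lceil R\rceil$, $\delta=R^{-K_1}$ and $\varepsilon=R^{-K_2}$. We choose first $K_1$, then $K_2$, then $K$ large. Let $\beta$ be a smooth function of integral one supported in $(-1,-1/2)$.

For $1\le j\le n$, apply Lemma 3.1 on $[-\delta,0]$ with $y_{-\delta}=0$ and $G(s)=j\varepsilon\,\beta(s/\delta)h$. Call the resulting process $w^j$, and extend it by $w$ before time $-\delta$. For $K_2$ large, the law of the whole path $w^j$ is within $1/R$ of that of $w$.

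Work on the event $E=\{\Lambda([-1,0])\le R\}$. There $w^j=w$ outside $[-\delta,0]$, so all these paths give the same $U$ and $V$. Their linearized flows $J^j$ satisfy

$$J^j_{-\delta,0}-J_{-\delta,0}=\int_{-\delta}^0J_{s,0}\,M_{w^j_s-w_s}\,J^j_{-\delta,s}\,ds .$$

By (3.2) and (3.3), both flows on subintervals of $[-\delta,0]$ differ from the identity by $O(R^C\delta)$, as maps $H^3\to H^1$ and as maps $H^2\to H$. By Lemma 3.1, $w^j-w=G+O(R^Cj\varepsilon\delta)$ in $H^3$. The integral therefore equals $j\varepsilon\delta\,(M_h+O(R^C\delta))$ as a map $H^3\to H$. Since $\|J_{-t,-\delta}\|_{0\to3}\le R^4$, we obtain

$$J^j-J=j\varepsilon\delta\big(M_hJ+O(R^C\delta)\big),\qquad M_hJ^j-M_hJ=O(R^C\delta) \tag{4.3}$$

in operator norm on $H$. The constant $C$ is independent of $K_1$ and $K_2$. Choose $K_1$ so that both error terms have norm at most $R^{-3}$.

Call a path *bad* if it belongs to the event in the lemma. Suppose that $E$ occurs and that $w^i,w^j$ are both bad, with $i<j$. By (4.3), $\|VM_hJU\|\ge R^{-1}-R^{-3}$, and so

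$$2R^{-K}\ge\|V(J^j-J^i)U\|\ge\varepsilon\delta\big(R^{-1}-R^{-3}-2nR^{-3}\big)\ge\frac{\varepsilon\delta}{2R}.$$

This is false for $K=K_1+K_2+2$. So on $E$, at most one of the $n$ paths is bad. Hence

$$\mathbb P(w\text{ is bad})\le\frac1R+\frac1n\sum_{j=1}^n\mathbb P(w^j\text{ is bad})\le\frac2R+\mathbb P(E^c)\le C_px^{-p}.\qquad∎$$

**Proposition 4.3.** *If in addition $\|V^*\|_{0\to6}\le1$, then*

$$-\log\|VJU\|\le K\big(\log^-\|V\|+\log^-\|JU\|+\log(1/t)\big)+X .$$

*Proof.* Let $x\ge1+\log(1/t)$ be an integer. We claim that

$$\mathbb P\big(\|V\|>e^{-x},\ \|JU\|>e^{-x},\ \|VJU\|\le e^{-Kx}\big)\le C_px^{-p}. \tag{4.4}$$

We may restrict to the event $\Lambda([-1,0])\le e^x$, on which $\|JU\|_{0\to6}\le e^{4x}$. Suppose the first two inequalities in (4.4) hold. For suitable unit vectors $v,v'$, Lemma 4.1 applies to $\xi=e^{-4x}JUv$ and $\chi=V^*v'$ with $\varepsilon=e^{-5x}$. It provides modes $k_1,k_2,k_3$.

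Let $h_1,h_2,h_3$ be independent copies, also independent of $w$, of

$$h=c_0\sum_k|k|^{-m-4}\zeta_ke_k,$$

where the $\zeta_k$ are independent and uniform on $[-1,1]$. For small $c_0$ we have $\|h\|_{m+2}\le1$, and by (3.2) the operators $VM_{h_3}$ and $VM_{h_3}M_{h_2}$ have norm at most one on $H$.

For any continuous linear map $L$ from $H^{m+2}$ to a normed space, conditioning on all coordinates except $\zeta_k$ gives

$$\mathbb P\big(\|Lh\|<e^{-x}c_0|k|^{-m-4}\|Le_k\|\big)\le e^{-x}.$$

Use this three times, given $w$, to replace $e_{k_1},e_{k_2},e_{k_3}$ by $h_1,h_2,h_3$. Outside an event of probability $3e^{-x}$, we get

$$\|VM_{h_3}M_{h_2}M_{h_1}JU\|\ge e^{-Kx}.$$

Now condition on the $h_i$ and apply Lemma 4.2 three times, with the future operators $VM_{h_3}M_{h_2}$, $VM_{h_3}$ and $V$. Each application removes one factor $M_{h_i}$ and multiplies the exponent by a constant. This proves (4.4).

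By (4.4), the largest integer $x$ for which that event occurs has uniformly bounded moments. To finish, take the least positive integer exceeding this one, $1+\log(1/t)$, $\log^-\|V\|$ and $\log^-\|JU\|$. ∎

### 4.3. Proof of Theorem 2.1

*Step 1: $a(0,T)$ has all moments for each integer $T$.* By (3.3), only the negative part needs a bound. By submultiplicativity, we may take $T$ to be a power of two. Put $\Lambda=\Lambda_0\cdots\Lambda_{T-1}$ and $\ell(I)=\log^-\|J_I\|$.

Let $I$ be a dyadic subinterval of $[0,T]$, with halves $I'=[r-s,r]$ and $I''=[r,r+s]$. Apply Proposition 4.3 at time $r$, with

$$t=\min(s,1),\qquad U=\Lambda^{-1}J_{r-s,r-t},\qquad V=\Lambda^{-1}t^3J_{r,r+s}.$$

This gives

$$\ell(I)\le K\big(\ell(I')+\ell(I'')+\log\Lambda+\log(1/t)\big)+X_I, \tag{4.5}$$

where the $X_I$ have uniformly bounded moments.

Fix a basis vector $e$. We have $\|(\nu\Delta+M_w^*)e\|\le C(1+\|w\|)$. Together with (3.4), this shows that $\langle J_Ie,e\rangle\ge1/2$ whenever $|I|\le c/\log\Lambda$. Let $d$ be the first dyadic generation whose intervals are this short. Then $2^d\le C_T\log\Lambda$. Iterating (4.5) down to generation $d$ gives

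$$\ell([0,T])\le C(2K)^{d}\Big(1+d+\log\Lambda+4^d\sum_{j\ge0}4^{-j}\sum_{I\text{ of generation }j}X_I\Big).$$

The factors $(2K)^d$ and $4^d$ are bounded by powers of $C_T\log\Lambda$. The double sum has all moments, since generation $j$ has $2^j$ intervals. So $\ell([0,T])$ has all moments.

*Step 2: reduction to one-step losses.* For integers $r<k<n$, define the nonnegative variables

$$L(r,k)=\log\Lambda_{k-1}+a(r,k-1)-a(r,k),\qquad L^*(k,n)=\log\Lambda_k+a(k+1,n)-a(k,n).$$

Apply Proposition 4.3 at time $k$, with

$$t=1,\qquad U=\frac{J_{r,k-1}}{\|J_{r,k-1}\|},\qquad V=\frac{J_{k,n}}{\Lambda_k\|J_{k+1,n}\|}.$$

Here $\|V^*\|_{0\to6}\le1$ by (3.3). Also $\log\|V\|=-L^*(k,n)$ and $-L(r,k)\le\log\|JU\|\le\log\Lambda_{k-1}$. Since $D(r,k,n)=\log\|V\|+\log\|JU\|-\log\|VJU\|$, we obtain

$$D(r,k,n)\le K\big(L(r,k)+L^*(k,n)\big)+X. \tag{4.6}$$

*Step 3: uniform bounds on the losses.* The point is that a large loss at time $k$ is paid only once over the next $T$ steps. By telescoping, (4.6) and Step 1,

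$$\sum_{j=1}^TL(0,k+j)=\sum_{j=0}^{T-1}\log\Lambda_{k+j}+D(0,k,k+T)-a(k,k+T)\le KL(0,k)+Y_k.$$

Here $\mathbb E|Y_k|^p\le C_{p,T}$, and $K$ does not depend on $T$. Thus $\gamma_k=\mathbb EL(0,k)^p$ satisfies

$$\sum_{j=1}^T\gamma_{k+j}\le(2K)^p\gamma_k+C_{p,T}. \tag{4.7}$$

Fix $T\ge2(2K)^p$. Then each $k$ is followed within $T$ steps by an index $k'$ with $\gamma_{k'}\le\gamma_k/2+C_{p,T}$. Since $\gamma_1<\infty$, the sequence is bounded along a subsequence with gaps at most $T$. By (4.7), it is bounded.

The same argument, run backward from $n$, bounds $\mathbb EL^*(k,n)^p$. It starts from

$$\sum_{j=1}^TL^*(k-j,n)=\sum_{j=1}^T\log\Lambda_{k-j}+D(k-T,k,n)-a(k-T,k).$$

Stationarity and (4.6) now give the uniform bound on $D$.

Finally, $\mathbb Ea(0,n)$ is subadditive in $n$, and $\mathbb Ea(0,n)-C$ is superadditive. This gives the last assertion. ∎

## 5. Proof of Theorem 2.2

### 5.1. Fluctuations of the norm

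Put $b(r,n)=a(r,n)-\lambda(n-r)$.

**Lemma 5.1.** *For every $p$, we have $\|b(0,N)\|_{L^p}\le C_p\sqrt N$. If $\lambda=0$, then $\mathbb Ea(0,N)^2\ge cN$ for all large $N$.*

*Proof.* Let $F_n(u)=\mathbb E[b(0,n)\mid w_0=u]$. By Theorem 2.1, the functions

$$d_n=F_n-P_1F_{n-1}=\mathbb E[b(0,1)-D(0,1,n)\mid w_0]$$

are bounded in every $L^p(\mu)$. Lemma 3.3 and the Cauchy–Schwarz inequality give

$$\|P_jd-\mu(d)\|_{L^p(\mu)}\le C_pe^{-cj}\|d\|_{L^{2p}(\mu)}.$$

We have $F_n=\sum_{j<n}P_jd_{n-j}$ and $0\le\mu(F_n)\le C$. So the $F_n$ are bounded in every $L^p(\mu)$.

Consider the martingale

$$Z_k=\mathbb E[b(0,N)\mid\mathcal F_k]=b(0,k)+F_{N-k}(w_k)-D_k,\qquad D_k=\mathbb E[D(0,k,N)\mid\mathcal F_k]\ge0 .$$

Its increments are bounded in every $L^p$, because $b(0,k+1)-b(0,k)=b(k,k+1)-D(0,k,k+1)$. Burkholder's inequality gives the first assertion.

Now let $\lambda=0$. For $k+T\le N$, subadditivity gives

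$$Z_{k+T}-Z_k\le a(k,k+T)+F_{N-k-T}(w_{k+T})+\big(D_k-F_{N-k}(w_k)\big). \tag{5.1}$$

Choose $R$, independent of $k$ and $N$, with two properties. First, $\mu(F_n\le R)\ge3/4$ for all $n$. Second, the $\mathcal F_k$-measurable event

$$\|w_k\|\le R,\qquad D_k-F_{N-k}(w_k)\le R$$

has probability at least $1/2$.

Next choose $T_0$ and $R'$ such that, for all $u$ in the unit ball,

$$\|P_{T_0}(u,\cdot)-\mu\|_{TV}\le\tfrac14,\qquad \mathbb P_u\big(a(0,T_0)>R'\big)\le\tfrac14.$$

This is possible by Lemma 3.3, (3.1) and (3.4). Let $T_1$ be given by Lemma 3.2 for $R$ and $\ell=2R+R'+1$, and put $T=T_1+T_0$.

Suppose the event above occurs and is followed by the contracting event of Lemma 3.2. Then, with conditional probability at least $1/4$, the right side of (5.1) is at most $-\ell+R'+2R=-1$. Thus $\mathbb E(Z_{k+T}-Z_k)^2\ge c$. Summing over disjoint blocks proves the second assertion. ∎

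### 5.2. The evolution of a small set

For a large number $x$, put $n=\lceil x^{1/8}\rceil$ and $N=\lceil x^{3/2}\rceil$. With $C_1$ as in (3.4), define two events:

- $S_1$: $\ C_1\int_0^n\|w\|^4\,dt\le x^{1/4}$.
- $S_2$: $\ \|w_{n+N}\|\le(x/2)^{1/100}$, and for all integers $n\le r<t\le n+N$ we have $|b(r,t)|\le x/10$ and $\log\Lambda_r\le x/100$.

Set

$$Y=x^{1/4}+1+\max\big(a(n,n+N),-x/10\big),\qquad x'=(x-Y)\,1_{S_1\cap S_2}.$$

**Lemma 5.2.** *Let $\lambda\le0$, let $x$ be large, and let $w$ start at a point $u$ with $\|u\|\le x^{1/100}$.*

1. *On $S_1\cap S_2$, we have $x/2\le x'\le1.1x$. Moreover, every solution starting within $e^{-x}$ of $u$ stays within $e^{-x/2}$ of $w$ at the times $0,1,\dots,n+N$, and ends within $e^{-x'}$ of $w_{n+N}$.*
2. *$\mathbb E_u[(x')^{3/2}]\ge x^{3/2}$.*

*Proof.* (1) Since $\lambda\le0$, on $S_2$ we have $a(r,t)\le x/10$ for $n\le r\le t\le n+N$. This gives the bounds on $x'$.

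Let $\rho$ be the difference of the two solutions. By (3.4), $\|\rho_t\|\le e^{x^{1/4}-x}\le e^{-0.99x}$ for $t\le n$. We show by induction that $\|\rho_t\|\le2e^{x/10}\|\rho_n\|$ for $n\le t\le n+N$. If this holds before time $t$, then (3.5) gives

$$\|\rho_t-J_{n,t}\rho_n\|\le\sum_{r=n}^{t-1}\|J_{r+1,t}\|\,\Lambda_r\|\rho_r\|^2\le4Ne^{0.31x}\|\rho_n\|^2\le e^{-x/2}\|\rho_n\|.$$

This closes the induction. It also gives

$$\|\rho_{n+N}\|\le\big(e^{a(n,n+N)}+e^{-x/2}\big)e^{x^{1/4}-x}\le e^{Y-x}.$$

(2) By (3.1), the integral defining $S_1$ has $L^p$ norm at most $C_px^{1/8+1/25}$. Hence $\mathbb P_u(S_1^c)=O(x^{-10})$.

The variable $\Xi=(x-Y)^{3/2}1_{S_2}$ is bounded by $2x^{3/2}$ and depends only on the path after time $n$. By Lemma 3.3,

$$\mathbb E_u[(x')^{3/2}]\ge\mathbb E\,\Xi-O(x^{-8}),$$

where the last expectation is stationary. Since $\sqrt N/x=O(x^{-1/4})$, Lemma 5.1 and a union bound give $\mathbb P(S_2^c)=O(x^{-10})$.

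If $\lambda<0$, then $a(n,n+N)\le\lambda N+x/10\le-x/10$ on $S_2$. Thus $x-Y\ge1.05x$ there, and the assertion follows.

If $\lambda=0$, then $Y=x^{1/4}+1+a(n,n+N)$ and $|Y|\le x/2$ on $S_2$. Theorem 2.1 and Lemma 5.1 give

$$\mathbb E[Y1_{S_2}]\le2x^{1/4},\qquad \mathbb E[Y^21_{S_2}]\ge cx^{3/2}.$$

By Taylor's formula, on $S_2$,

$$(x-Y)^{3/2}\ge x^{3/2}-\tfrac32x^{1/2}Y+\tfrac14x^{-1/2}Y^2 .$$

Therefore $\mathbb E\,\Xi\ge x^{3/2}-Cx^{3/4}+cx$. This proves the assertion for large $x$. ∎

### 5.3. Proof of Theorem 2.2

Suppose that $\lambda\le0$, and that $\mathcal R=\{\omega:\operatorname{diam}\mathcal A(\omega)>\delta_0\}$ has positive probability for some $\delta_0>0$. Put

$$\tau(\omega)=\min\{t\ge1:\theta^t\omega\in\mathcal R\},\qquad \varrho_t=\sup_{v\in\mathcal A(\theta^t\omega)}\|v-w_t\|.$$

Choose $x_0$ so large that Lemma 5.2 holds for $x\ge x_0/2$, and $2e^{-x_0/4}<\delta_0$.

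*Step 1: a small attractor regrows in finite mean time.* The attractor lies in some fixed ball with probability at least $1/2$, and it is independent of the future noise. By Lemma 3.2 and stationarity, the event

$$E_0=\{\|w_0\|\le1,\ \varrho_0\le e^{-x_0}\}$$

has positive probability. By ergodicity of $\theta$, there is $T$ such that

$$E=E_0\cap\{\theta^{-j}\omega\in\mathcal R\text{ for some }0\le j\le T\}$$

also has positive probability. Note that $E\in\mathcal F_0$.

If $-j$ is the last visit to $\mathcal R$ up to time zero, then $\tau(\omega)\le\tau(\theta^{-j}\omega)$. Kac's lemma states that $\mathbb E[\tau1_{\mathcal R}]=1$. Therefore

$$\mathbb E[\tau1_E]\le T+1. \tag{5.2}$$

*Step 2: a submartingale.* Condition on $E$. We define stopping times $t_j$ and numbers $x_j$, starting with $t_0=0$ and $x_0$. If $x_j<x_0/2$, both sequences are constant from then on. Otherwise, apply Lemma 5.2 from time $t_j$ with $x=x_j$, and set

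$$t_{j+1}=t_j+n+N,\qquad x_{j+1}=x'.$$

By Lemma 5.2(1), the definition of $S_2$ and the strict invariance of $\mathcal A$, we have $\|w_{t_j}\|\le x_j^{1/100}$ and $\varrho_{t_j}\le e^{-x_j}$ whenever $x_j>0$. So the lemma applies at each stage. By its second assertion and the strong Markov property, $x_j^{3/2}$ is a submartingale.

*Step 3: the contradiction.* If a stage ends with $x_{j+1}>0$, the attractor has diameter at most $2e^{-x_0/4}<\delta_0$ at all integer times up to $t_{j+1}$. Hence $\tau>t_{j+1}$, and

$$x_{j+1}^{3/2}\le2x_j^{3/2}\le2(t_{j+1}-t_j)\le2\tau.$$

Since $\tau$ is finite, the sequence stops at a value $x_\infty<x_0/2$. The submartingale is dominated by $x_0^{3/2}+2\tau$, which is integrable on $E$ by (5.2). Dominated convergence gives

$$x_0^{3/2}\le\mathbb E\big[x_\infty^{3/2}\mid E\big]\le(x_0/2)^{3/2},$$

which is impossible. Thus $\operatorname{diam}\mathcal A(\omega)=0$ almost surely. ∎

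## 6. Proof of Theorem 2.3

We use the following case of the criterion of Lian, Liu, Lu and Zhang.

**Lemma 6.1** ([LLLZ1, Theorem 2.6]). *Consider independent, identically distributed $C^2$ maps of a separable Hilbert space, driven by a Gaussian noise, with an ergodic stationary measure. Assume the following.*

1. *The maps and their derivatives are injective, and the derivatives are compact.*
2. *The sample measures are carried by a strictly invariant random compact set. The $C^2$ norm of the map on the $1$-neighborhood of this set has integrable $\log^+$.*
3. *The map is differentiable along Cameron–Martin directions, and is $C^2$ along finite-dimensional spaces of them. Its derivative with respect to the noise has dense range with positive probability.*

*If the top Lyapunov exponent is positive, then the sample measures are SRB measures. Their entropy relative to the noise is the sum of the positive exponents, counted with multiplicity.*

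*Proof of Theorem 2.3. Step 1: each condition implies (f).* If $\lambda\le0$, the attractor is a point by Theorem 2.2. Then (a), (c), (d), (e) and (g) fail. Pullback attraction to a point implies forward synchronization in probability, so (b) fails as well.

*Step 2: (f) implies (g).* We check the hypotheses of Lemma 6.1 for $\phi(1,\omega)$. Ergodicity follows from Lemma 3.3, and the first hypothesis was recalled in Section 2.

For the third, the solution depends smoothly on a square-integrable force. The adjoint of its derivative with respect to the noise sends $\chi$ to the function $t\mapsto QJ_{t,1}^*\chi$. If this function vanishes, then $Q\chi=0$, and so $\chi=0$. Hence the range is dense.

For the second, we use the set $\mathcal A$. Let $z$ be the stationary solution of $dz=(\nu\Delta-\gamma)z\,dt+Q\,dW$. For any solution $w$ of (1.1), the function $v=w-z$ satisfies

$$\tfrac d{dt}\|v\|^2\le(-c+C\|z\|_3)\|v\|^2+C_\gamma(1+\|z\|_3^4), \tag{6.1}$$

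with $c$ and $C$ independent of $\gamma$. Consequently,

$$\sup_{u\in\mathcal A(\omega)}\|u-z_0\|^2\le C_\gamma\int_{-\infty}^0\exp\Big(ct+C\int_t^0\|z\|_3\,ds\Big)(1+\|z_t\|_3^4)\,dt .$$

Given $p$, take $\gamma$ large. Itô's formula for $\|z\|_3^2$ and the exponential martingale inequality then give

$$\mathbb E\exp\Big(2pC\int_t^0\|z\|_3\,ds\Big)\le C_pe^{pc|t|}.$$

So the radius of $\mathcal A$ has all moments. By (6.1), the same is true of the supremum $R_*$ of $\|w_t\|$ over $0\le t\le1$ and over initial conditions within distance one of $\mathcal A(\omega)$. The energy estimates used for (3.4) and (3.5) bound the $C^2$ norm of $\phi(1,\omega)$ on this neighborhood by $\exp(C(1+R_*^4))$. The second hypothesis follows, and Lemma 6.1 gives (g).

*Step 3: (g) implies the remaining conditions.* The variational principle [HL, Proposition 3.7] gives $h_{\rm top}(\phi,\mathcal A)\ge h_\mu>0$, which is (e).

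Theorems 2.1 and 2.4 of [HL] apply to an injective continuous random dynamical system over an ergodic Polish system. They state that a strictly invariant random compact set of positive topological entropy has a weak horseshoe and is Li–Yorke chaotic. This gives (c) and (d), and hence (a).

Finally, suppose that (b) fails. Then

$$\mathbb E\iint\min(1,\|u-u'\|)\,d\mu_\omega\,d\mu_\omega=\lim_{n\to\infty}\iint\mathbb E\min\big(1,\|\phi(n,\omega)u-\phi(n,\omega)u'\|\big)\,d\mu\,d\mu=0 .$$

The sample measures are then point masses, so $h_\mu=0$. This contradicts (g). ∎
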